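\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{bks}{Quantitative BKS Theorem}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\epsilon}
\numberwithin{equation}{section}

\title[Unconditional noise sensitivity for the crossing of a square]{Unconditional noise sensitivity and diverging variance for the left-right crossing of a square in first-passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

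\begin{document}

\begin{abstract}
Consider first-passage percolation on $\Z^2$ with independent weights taking two values $0<a<b$, and let $T_n$ be the least weight of a left-right crossing of $[0,n]^2$. We prove that the event that $T_n$ exceeds its median is noise sensitive, with no hypothesis on the limit shape. The same holds at every level, and for the time $\tau(n,k)$ of the best crossing with vertical displacement at most $k$, uniformly in $k\le n$. Dembin and Elboim proved this for $k\le n^{1/2-\ep}$, and reached $T_n$ only under a curvature hypothesis which is not known for any weight distribution.

We also show unconditionally that $\var(T_n)\ge c\sqrt{\log n}$ for a large class of weight distributions, and that noise sensitivity holds in this class under Gaussian noise.

The proof combines an argument of Kane, on the sensitivity of a union of monotone events, with the fact that a Lipschitz curve is nearly straight at most scales.
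\end{abstract}

\maketitle

\section{Introduction}

In first-passage percolation, introduced by Hammersley and Welsh \cite{HW}, the edges $e$ of $\Z^2$ carry independent non-negative weights $t_e$ with a common law $G$. The weight of a path $\gamma$ and the passage time between two vertices are
\[
T(\gamma):=\sum_{e\in\gamma}t_e,\qquad T(u,v):=\inf_{\gamma:u\to v}T(\gamma).
\]
Background can be found in \cite{Kesten,ADH}. This paper concerns the least weight of a path across a large square: how much it fluctuates, and how it reacts to a small amount of noise.

Our standing assumption is
\begin{equation}\label{REG}
G\text{ is not a point mass},\quad G(\{0\})<\tfrac12,\quad \E[e^{\theta t_e}]<\infty\text{ for some }\theta>0. \tag{REG}
\end{equation}
The main example is the two-point law
\begin{equation}\label{ATO}
G(\{a\})=p,\quad G(\{b\})=1-p,\qquad 0<a<b<\infty,\quad 0<p<1. \tag{ATO}
\end{equation}
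Constants $C,c>0$ depend only on $G$ and may change from line to line. The same goes for the threshold implicit in ``$n$ large''.

\subsection{The time constant and the limit shape}

Under \eqref{REG} there is a norm $\mu$ on $\R^2$ such that $T(0,nx)/n\to\mu(x)$ almost surely and in $L^1$, for each $x\in\Z^2$; see \cite{Kesten,ADH}. Its unit ball is the \emph{limit shape}. Put $\mu_0:=\mu(\mathrm e_1)>0$. Since $\mu$ is convex and has the symmetries of the lattice,
\begin{equation}\label{eq:norm}
\mu(x)\ge\mu_0\max\{|x_1|,|x_2|\}\qquad\text{for all }x=(x_1,x_2)\in\R^2 .
\end{equation}
We need no finer information about the geometry of the limit shape.

\subsection{Noise sensitivity and the BKS theorem}\label{sec:BKS}

Assume \eqref{ATO}, and let $t^\ep$ be obtained from $t=(t_e)$ by resampling each weight independently with probability $\ep$. Boolean functions $f_n$ of finitely many weights form a \emph{noise sensitive} sequence if $\cov(f_n(t),f_n(t^\ep))\to0$ for each $\ep\in(0,1)$. The \emph{influence} $\Inf_e(f)$ is the probability that switching $t_e$ to its other value changes $f$. Benjamini, Kalai and Schramm \cite{BKS} showed that $\sum_e\Inf_e(f_n)^2\to0$ implies noise sensitivity.

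For general $G$ we realize the weights by independent standard Gaussians $(\xi_e)$:
\[
t_e=G^{-1}(\Phi(-\xi_e)),\qquad G^{-1}(u):=\inf\{s:G([0,s])\ge u\}.
\]
Here $\Phi$ is the Gaussian distribution function, and $\varphi$ will denote its density. Note that $t_e$ is a non-increasing function of $\xi_e$. \emph{Gaussian noise} replaces $\xi$ by $\xi^\ep:=\sqrt{1-\ep^2}\,\xi+\ep\xi'$, where $\xi'$ is an independent copy of $\xi$. For an event $A$, set
\[
I_e(A):=\E[\xi_e\one_A].
\]

Call $A$ \emph{decreasing} if it is determined by the weights and is preserved when they are lowered. In that case there is $\theta_e\in[-\infty,\infty]$, a function of $(\xi_{e'})_{e'\ne e}$, such that $A$ occurs for $\xi_e>\theta_e$ and fails for $\xi_e<\theta_e$. Therefore
\begin{equation}\label{eq:geom}
I_e(A)=\E[\varphi(\theta_e)]\ge0,
\end{equation}
which is the geometric influence of Keller, Mossel and Sen \cite{KMS}. Under \eqref{ATO}, $\theta_e$ equals $-\Phi^{-1}(p)$ when $e$ is pivotal and is infinite otherwise, so
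\begin{equation}\label{eq:twopoint}
I_e(A)=\varphi(\Phi^{-1}(p))\,\Inf_e(\one_A).
\end{equation}
We use the following forms of the BKS criterion.

\begin{bks}
Let $A$ be a decreasing event depending on finitely many weights, let $f=\one_A$ and let $\ep\in(0,1)$.
\begin{enumerate}
\item \textup{(Keller--Kindler \cite[Theorem 7]{KK})} Under \eqref{ATO},
\[
\cov\big(f(t),f(t^\ep)\big)\le C\Big(\sum_e\Inf_e(f)^2\Big)^{c\ep}.
\]
\item \textup{(Keller--Mossel--Sen \cite{KMS})} Viewing $f$ as a function of $\xi$,
\[
\cov\big(f(\xi),f(\xi^\ep)\big)\le C\Big(\sum_e I_e(A)^2\Big)^{c\ep^2}.
\]
\end{enumerate}
\end{bks}

\subsection{Main results}

A \emph{crossing} is a self-avoiding path in the strip $[0,n]\times\Z$ which starts on $\{0\}\times\Z$ and ends on $\{n\}\times\Z$. Its \emph{height}, or vertical displacement, is the difference between its highest and its lowest row. Let $Q:=[0,n]^2$ and let $\cP_k(n)$ be the set of crossings contained in $Q$ with height at most $k$. Define
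\[
\tau(n,k):=\min_{\gamma\in\cP_k(n)}T(\gamma),\qquad T_n:=\tau(n,n).
\]
A minimizer is called a \emph{geodesic} for $\tau(n,k)$. The $\alpha$-quantile of a random variable $X$ is $q_\alpha(X):=\sup\{x:\P(X\le x)\le\alpha\}$. Finally, let
\[
\Delta(n,k):=\min\Big\{(\log n)^{-1/9},\ \frac kn\log^2\frac{2n}k\Big\}.
\]

\begin{thm}\label{thm:main}
Assume \eqref{ATO}. For all $n\ge2$, $1\le k\le n$, $q\in\R$ and $\ep\in(0,1)$, the function $f=\one_{\{\tau(n,k)\ge q\}}$ satisfies
\[
\sum_e\Inf_e(f)^2\le C\Delta(n,k)\qquad\text{and}\qquad\cov\big(f(t),f(t^\ep)\big)\le C\Delta(n,k)^{c\ep}.
\]
In particular, for every $\alpha\in(0,1)$ and every sequence $1\le k_n\le n$, the events $\{\tau(n,k_n)\ge q_\alpha(\tau(n,k_n))\}$ are noise sensitive. This includes the events $\{T_n\ge q_\alpha(T_n)\}$.
\end{thm}

The same proof applies to general weights under Gaussian noise.

\begin{thm}\label{thm:gauss}
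Assume \eqref{REG}. For $n,k,q,\ep$ and $f$ as in Theorem~\ref{thm:main},
\[
\cov\big(f(\xi),f(\xi^\ep)\big)\le C\Delta(n,k)^{c\ep^2}.
\]
\end{thm}

Our last result bounds the fluctuations from below.

\begin{thm}\label{thm:var}
Assume \eqref{REG}. For all $n\ge2$ and $1\le k\le n$,
\begin{equation}\label{eq:smallball}
\sup_{x\in\R}\P\big(\tau(n,k)\in[x,x+1]\big)\le C\min\bigg\{(\log n)^{-1/4},\ \sqrt{\frac kn\log\frac{2n}k}\bigg\}
\end{equation}
and
\begin{equation}\label{eq:var}
\var(\tau(n,k))\ge c\max\Big\{\sqrt{\log n},\ \frac{n}{k\log(2n/k)}\Big\}.
\end{equation}
In particular, $\var(T_n)\ge c\sqrt{\log n}$.
\end{thm}

\subsection{Remarks and extensions}

By \eqref{eq:smallball}, the probability that $\tau(n,k_n)$ is at least its $\alpha$-quantile tends to $1-\alpha$. So the quantile events in Theorem~\ref{thm:main} are not degenerate.

The noise may vanish with $n$. In Theorem~\ref{thm:main} the covariance tends to zero whenever $\ep_n\log\log n\to\infty$. If $k_n\le n^{1-\delta}$ for a fixed $\delta>0$, then $\ep_n\log n\to\infty$ is enough.

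We do not expect the powers of $\log n$ to be sharp: the predicted order of $\var(T_n)$ is $n^{2/3}$. We do not treat resampling noise for weights with more than two values. Nor do we settle noise sensitivity of the point-to-point time $T(0,n\mathrm e_1)$, because Section~\ref{sec:ns} relies on the freedom to translate a crossing vertically.

\subsection{Comparison with previous works}

Benjamini asked whether being above the median is a noise sensitive property of passage times. Ahlberg and de la Riva \cite{AR}, who record the question for $T(0,n\mathrm e_1)$, introduced $\tau(n,k)$ and proved noise sensitivity for $k\le n^{1/22-\ep}$.

The closest work to ours is that of Dembin and Elboim \cite{DE}. Under \eqref{ATO}, their Theorem 1.1 gives noise sensitivity in three regimes:
\begin{enumerate}
\item for $k\le e^{-C\sqrt{\log n}}n^{1/2}$, unconditionally;
\item for $k\le n^{1-\ep}$, if the limit shape is not a polygon with few sides, which is known when $b/a$ is close enough to $1$;
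\item for all $k\le n$, if moreover $\mu(\mathrm e_1+h\mathrm e_2)-\mu(\mathrm e_1)\ge ch^2$ for $|h|<1$.
\end{enumerate}
Theorem~\ref{thm:main} removes both hypotheses on the limit shape.

For the variance, \cite[Theorem 1.2]{DE} gives $\var(\tau(n,k))\ge e^{-C\sqrt{\log(n/k)}}\,n/k$. In \eqref{eq:var} the loss is reduced to one logarithm. Under the curvature hypothesis in (3), the bound $\var(T_n)\ge cn^{1/4-\ep}$ is proved by Damron, Houdr\'e and \"Ozdemir \cite{DHO} for exponential weights and in \cite{DE} more generally. That conditional bound is much larger than ours. Without curvature, the best bound on $\var(T_n)$ that we know of was a constant. Its divergence, and the decay of the small ball probability of $T_n$, are pointed out as open in \cite{AR}.

There has been recent progress on related questions. Ahlberg, Hillairet and Toropova \cite{AHT} prove noise sensitivity in geometric last-passage percolation, using the stationary version of that model. A preprint of OpenAI \cite{OAI} establishes differentiability of the limit shape for Gamma weights and strict convexity for exponential weights; see \cite{JRS} for differentiability in the corner growth model. These statements do not cover \eqref{ATO} and do not give the quadratic bound in (3). We use none of them.

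Several of our tools come from elsewhere. Lemma~\ref{lem:kane} is a weighted Gaussian version of Kane's argument \cite{Kane} for intersections of half-spaces. That Lipschitz curves are flat at most scales goes back to Dorronsoro \cite{Dor} and Jones \cite{Jones}. The resulting gain of $(\log n)^{1/4}$ is the one familiar from the matching theorem of Leighton and Shor \cite{LS}; see also \cite{TalBook,DW}. Averaging over translations to spread out influences is an idea of Benjamini, Kalai and Schramm \cite{BKS03}. From \cite{DE} we take the Gaussian encoding, the comparison of disjoint strips, and the way of counting heavy edges on a geodesic.

\subsection{Sketch of proof}

Let $A=\{T_n\le q\}$. Suppose that every relevant crossing lies in one of $e^H$ sets, each having at most $s$ edges. Kane's argument then bounds the total influence $\sum_eI_e(A)$ by $C\sqrt{sH}$. Geodesics stay close to graphs of Lipschitz functions, and these can be covered by $e^{Cn/\ell}$ tubes of width $\ell$. For every $\ell$ this gives $\sqrt{sH}\approx n$, which just fails to be useful.

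However, a single Lipschitz function cannot bend at all scales. Among $c\log n$ dyadic scales, there is always an $\ell$ at which it is piecewise affine up to an average error $\ell/\sqrt{\log n}$. If each crossing is allowed to choose its own scale, the tubes become thinner by a factor $\sqrt{\log n}$ while their number stays $e^{Cn/\ell}$. The total influence is thus at most $Cn(\log n)^{-1/4}$, and Theorem~\ref{thm:var} follows. A change of variable upgrades this to an $\ell^2$ bound on the total influences of the columns. This replaces the hypothesis on the number of sides in \cite{DE}.

It remains to show that the influence of a column is spread over many rows. If the relevant crossings have height at most $(1-\eta)n$, a small vertical shift of the square rarely changes $A$, and we can average over shifts. A taller geodesic must follow a diagonal of the square, and \eqref{eq:norm} does not exclude this. But two fast diagonal crossings can be recombined into a fast V-shaped one, and the square contains of order $1/\eta$ disjoint V-shapes. Hence fast diagonal crossings are rare unless $A$ is almost certain.

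\subsection{Organization of the paper}

Section~\ref{sec:inf} contains the influence bounds. Theorem~\ref{thm:var} is proved in Section~\ref{sec:var}, and Theorems~\ref{thm:main} and~\ref{thm:gauss} in Section~\ref{sec:ns}. Two estimates on geodesics, Propositions~\ref{prop:tame} and~\ref{prop:heavy}, are postponed to Section~\ref{sec:geo}. We assume \eqref{REG} throughout.

\section{Influence bounds for unions of path events}\label{sec:inf}

For a family $\Gamma$ of crossings contained in $Q$ and $q\in\R$, write
\[
A(\Gamma,q):=\{T(\gamma)\le q\text{ for some }\gamma\in\Gamma\}.
\]
This is a decreasing event. In this section we bound its influences when the members of $\Gamma$ have small height, and when they are close to Lipschitz graphs.

\subsection{An inequality of Kane type}

\begin{lem}\label{lem:kane}
Let $A=A_1\cup\dots\cup A_M$, where $A_i$ is a decreasing event depending only on the weights in a finite set $U_i$ of edges. Put $B_i:=A_i\setminus(A_1\cup\dots\cup A_{i-1})$. Then, for every edge $e$,
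\begin{equation}\label{eq:kane1}
0\le I_e(A)\le\sum_{i:\,e\in U_i}I_e(B_i).
\end{equation}
Consequently, for any numbers $g_e\ge0$,
\begin{equation}\label{eq:kane2}
\sum_eg_eI_e(A)\le\E\Big[\max_{i\le M}\Big(\sum_{e\in U_i}g_e\xi_e\Big)_+\Big].
\end{equation}
\end{lem}

\begin{proof}
The events $B_i$ partition $A$, so $I_e(A)=\sum_iI_e(B_i)$. If $e\notin U_i$, then $\one_{B_i}=\one_{A_i}\prod_{j<i}(1-\one_{A_j})$ is a non-increasing function of $\xi_e$, and so $I_e(B_i)\le0$. Together with \eqref{eq:geom}, this proves \eqref{eq:kane1}. Multiplying by $g_e$ and summing gives
\[
\sum_eg_eI_e(A)\le\sum_i\E\Big[\one_{B_i}\sum_{e\in U_i}g_e\xi_e\Big].
\]
Since the $B_i$ are disjoint, \eqref{eq:kane2} follows.
\end{proof}

We also record two standard facts: Bessel's inequality and the level-one inequality.

\begin{lem}
For any events $A$ and $B$ with $\P(B)>0$ in the last inequality,
\begin{gather}
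\sum_eI_e(A)^2\le\P(A^c),\qquad\sum_e\big(I_e(A)-I_e(B)\big)^2\le\P(A\triangle B),\label{eq:bessel}\\
\sum_eI_e(B)^2\le2\,\P(B)^2\log\frac1{\P(B)}.\label{eq:level1}
\end{gather}
\end{lem}

\begin{proof}
The $\xi_e$ are centered and orthonormal, which gives \eqref{eq:bessel}. For \eqref{eq:level1}, let $X=\sum_eg_e\xi_e$ with $\sum_eg_e^2=1$. By Jensen's inequality, $\exp(s\,\E[X\mid B])\le e^{s^2/2}/\P(B)$ for all $s>0$. Hence $\E[X\mid B]\le\sqrt{2\log(1/\P(B))}$. Now take the supremum over $g$.
\end{proof}

\subsection{Crossings of small height}

The next proposition already implies noise sensitivity for $k=o(n)$.

\begin{prop}\label{prop:strips}
For $1\le k\le n$, $q\in\R$ and $A=\{\tau(n,k)\le q\}$,
\[
\sum_eI_e(A)\le C\sqrt{nk\log\frac{2n}k}\qquad\text{and}\qquad\sum_eI_e(A)^2\le C\,\frac kn\log^2\frac{2n}k .
\]
\end{prop}

\begin{proof}
For integers $0\le i\le n/k$, let $A_i$ be the event that some $\gamma\in\cP_k(n)$ with lowest row in $[ik,(i+1)k)$ has $T(\gamma)\le q$. It depends only on the set $U_i$ of edges of $Q$ with both endpoints in the rows $ik,\dots,(i+2)k-1$. There are $M\le n/k+1$ such events and their union is $A$. Moreover $|U_i|\le8nk$, and each edge lies in at most two of the $U_i$.

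The expected maximum of $M+1$ centered Gaussians of variance at most $\sigma^2$ is at most $\sigma\sqrt{2\log(M+1)}$. So the first bound follows from \eqref{eq:kane2} with $g\equiv1$.

For the second bound we may assume, by \eqref{eq:bessel}, that $k\le n/2$ and $\P(A^c)\ge k/n$. Let $p_*$ be the probability that $[0,n]\times[0,2k-1]$ contains a crossing of height at most $k$ and weight at most $q$. The square contains at least $n/(4k)$ disjoint translates of this rectangle. Thus $k/n\le(1-p_*)^{n/(4k)}$, and so $p_*\le4(k/n)\log(n/k)$.

Let $B_i$ be as in Lemma~\ref{lem:kane} and put $p_i:=\P(B_i)$. Then $p_i\le p_*$ and $\sum_ip_i\le1$. By \eqref{eq:kane1} and \eqref{eq:level1},
\[
\sum_eI_e(A)^2\le2\sum_i\sum_eI_e(B_i)^2\le4p_*\sum_ip_i\log\frac1{p_i}\le4p_*\log(M+1).
\]
The last step is the entropy bound for a distribution on $M+1$ points.
\end{proof}

\subsection{Tame crossings}

From now on $\lambda:=n^{9/10}$.

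\begin{definition}
A crossing $\gamma$ is \emph{tame} if, whenever it visits $u=(u_1,u_2)$ before $v=(v_1,v_2)$,
\begin{equation}\label{eq:tame}
|u_2-v_2|\le(v_1-u_1)_++\lambda .
\end{equation}
\end{definition}

Tameness is preserved by vertical translations and by reflections in horizontal lines. It implies that
\begin{equation}\label{eq:tame2}
|u_2-v_2|\le|u_1-v_1|+\lambda\qquad\text{for all }u,v\in\gamma .
\end{equation}
The following proposition, proved in Section~\ref{sec:geo}, lets us discard the other crossings.

\begin{prop}\label{prop:tame}
For $1\le k\le n$, with probability at least $1-C/n$, all geodesics for $\tau(n,k)$ are tame.
\end{prop}

The \emph{base} of an edge $e$ is its left endpoint if $e$ is horizontal, and its lower endpoint otherwise. Let $x(e)$ be the first coordinate of the base. Here is the main estimate of the paper.

\begin{prop}\label{prop:columns}
Let $n$ be large, let $\Gamma$ be any family of tame crossings contained in $Q$, and let $q\in\R$. Put $W(x):=\sum_{e:\,x(e)=x}I_e(A(\Gamma,q))$. Then
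\[
\sum_{x=0}^nW(x)^2\le\frac{Cn}{\sqrt{\log n}} .
\]
In particular, by the Cauchy--Schwarz inequality, $\sum_eI_e(A(\Gamma,q))\le Cn(\log n)^{-1/4}$.
\end{prop}

It rests on a deterministic covering lemma. A \emph{bracket} is a pair $\psi=(\psi^-,\psi^+)$ of bounded measurable functions on $[0,1)$ with $\psi^-\le\psi^+$. Its \emph{area} is $\int_0^1(\psi^+-\psi^-)$. It \emph{contains} a function $F$ if $\psi^-\le F\le\psi^+$ on $[0,1)$.

\begin{lem}\label{lem:cover}
There is an absolute constant $C_0$ such that, for every integer $L\ge1$, there are sets of brackets $\cB_{L+1},\dots,\cB_{2L}$ with the following properties.
\begin{enumerate}
\item $|\cB_j|\le\exp(C_02^j)$.
\item Each bracket in $\cB_j$ has area at most $10\cdot2^{-j}/\sqrt L$.
\item Each $1$-Lipschitz function $F:[0,1]\to[0,1]$ is contained in a bracket from $\bigcup_j\cB_j$.
\end{enumerate}
\end{lem}

We first deduce the proposition from the lemma.

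\begin{proof}[Proof of Proposition~\ref{prop:columns}]
Since $W\ge0$, it suffices to show that
\begin{equation}\label{eq:dual}
\sum_xg_xW(x)\le C\sqrt n\,(\log n)^{-1/4}
\end{equation}
for all $g_0,\dots,g_n\ge0$ with $\sum_xg_x^2=1$. Fix such a $g$.

We begin by stretching the columns on which $g$ is large. Let
\[
\nu_x:=\frac1{2(n+1)}+\frac{g_x^2}2,
\]
and divide $[0,1)$ into consecutive half-open intervals $J_0,\dots,J_n$ of lengths $\nu_0,\dots,\nu_n$. Let $X:[0,1]\to[0,n+1]$ be the continuous increasing map which sends each $J_x$ affinely onto $[x,x+1)$. Its slope is at most $2(n+1)\le4n$.

Apply Lemma~\ref{lem:cover} with $L:=\lfloor\frac1{40}\log_2n\rfloor$, so that $2^j\le n^{1/20}$ for $j\le2L$. For each bracket $\psi$ define the tube
\[
V_\psi:=\big\{(x,y)\in Q\cap\Z^2:\ 4n\psi^-(s)-1\le y\le4n\psi^+(s)+\lambda+1\ \text{ for all }s\in J_x\big\}.
\]

We claim that every $\gamma\in\Gamma$ has all its vertices in one of these tubes. For real $x\in[0,n+1]$ let
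\[
h(x):=\min_{v\in\gamma}\big(v_2+|x-v_1|\big).
\]
This function is $1$-Lipschitz. It takes values in $[0,n+1]$, because $\gamma$ visits every column. By \eqref{eq:tame2}, $h(x)\le y\le h(x)+\lambda$ for each vertex $(x,y)\in\gamma$. The function $F:=(h\circ X)/(4n)$ is $1$-Lipschitz with values in $[0,1]$, so some bracket $\psi$ contains it. Since $|4nF(s)-h(x)|\le1$ for $s\in J_x$, the vertices of $\gamma$ lie in $V_\psi$, as claimed.

Let $U_\psi$ be the set of edges whose base is in $V_\psi$. Let $A_\psi$ be the event that some $\gamma\in\Gamma$ with all vertices in $V_\psi$ has $T(\gamma)\le q$. Then $A_\psi$ depends only on $U_\psi$, and $A(\Gamma,q)=\bigcup_\psi A_\psi$. By \eqref{eq:kane2},
\begin{equation}\label{eq:maxS}
\sum_xg_xW(x)\le\E\big[\max_\psi\,(S_\psi)_+\big],\qquad S_\psi:=\sum_{e\in U_\psi}g_{x(e)}\xi_e .
\end{equation}

Take $\psi\in\cB_j$ and let $n_x$ be the number of vertices of $V_\psi$ in column $x$. For every $s\in J_x$ we have $n_x\le4n(\psi^+(s)-\psi^-(s))+\lambda+3$. Integrating over $s\in[0,1)$ gives
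\[
\sum_x\nu_xn_x\le\frac{40n}{2^j\sqrt L}+\lambda+3\le\frac{41n}{2^j\sqrt L}
\]
for large $n$, since $n/2^j\ge n^{19/20}$. Each vertex is the base of two edges, and $g_x^2\le2\nu_x$. So the centered Gaussian $S_\psi$ has variance at most $2^{-j}\sigma^2$, where $\sigma^2:=164\,n/\sqrt L$. For $u$ larger than an absolute constant, a union bound now gives
\[
\P\big(\max_\psi S_\psi>u\sigma\big)\le\sum_{j=L+1}^{2L}\exp\Big(2^j\Big(C_0-\frac{u^2}2\Big)\Big)\le2e^{-u^2/2}.
\]
Hence the right side of \eqref{eq:maxS} is at most $C\sigma$, which proves \eqref{eq:dual}.
\end{proof}

\subsection{Covering Lipschitz functions}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Fix $L<j\le2L$ and put $N:=2^j$ and $r:=1/(N\sqrt L)$. Consider all integers $z_0,\dots,z_N\in[0,1/r]$ and $h_0,\dots,h_{N-1}\ge0$ such that
\begin{equation}\label{eq:data}
\sum_{m=1}^{N-1}|z_{m+1}-2z_m+z_{m-1}|\le26N,\qquad\sum_{m=0}^{N-1}h_m\le4N .
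\end{equation}
Let $z(s)$ be the piecewise affine interpolation of the points $(m/N,z_m)$. Define a bracket by
\[
\psi^\pm(s):=r\big(z(s)\pm(h_m+1)\big)\qquad\text{for }s\in K_m:=[m/N,(m+1)/N),
\]
and let $\cB_j$ be the set of brackets obtained in this way.

Each of them has area $\frac{2r}N\sum_m(h_m+1)\le10r$, which is (2). For an integer $D$, the number of vectors in $\Z^N$ with $\ell^1$ norm at most $DN$ is at most $2^N\binom{DN+N}N\le2^{(D+2)N}$. The sequence $(z_m)$ is determined by $z_0$, $z_1$ and its second differences, and $1/r\le N^2$. Thus $|\cB_j|\le(1+N^2)^22^{34N}$, which gives (1).

To prove (3), let $F$ be given. Let $F_i$ be its piecewise affine interpolation at the multiples of $2^{-i}$. On a dyadic interval $K$ of length $2^{-i}$, the function $F_{i+1}-F_i$ is a tent: it vanishes at the endpoints, takes some value $c_K$ at the midpoint, and has slopes $\pm2^{i+1}c_K$. Put $\beta_i:=\|F_{i+1}'-F_i'\|_{L^2[0,1]}$. The functions $F_{i+1}'-F_i'$ are orthogonal to each other and to the constant $F_0'$, and $|F_i'|\le1$. Hence $\sum_{i\ge0}\beta_i^2\le1$. By a direct computation and the Cauchy--Schwarz inequality,
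\begin{equation}\label{eq:tents}
\Big(\sum_{|K|=2^{-i}}c_K^2\Big)^{1/2}=\frac{2^{-i/2}\beta_i}2,\qquad\sum_{|K|=2^{-i}}|c_K|\le\frac{\beta_i}2 .
\end{equation}

Let $\bar\beta_j:=\sum_{i\ge0}2^{-|i-j|/2}\beta_i$. Since $\sum_{i\in\Z}2^{-|i|/2}<6$, Young's inequality gives $\sum_j\bar\beta_j^2\le36$. We can therefore choose $j\in\{L+1,\dots,2L\}$ with
\[
\bar\beta_j\le6/\sqrt L=6Nr ,
\]
where $N$ and $r$ now refer to this $j$.

The finer scales control the distance from $F$ to $F_j$. Indeed,
\[
d_m:=\sup_{K_m}|F-F_j|\le\sum_{i\ge j}\ \max_{K\subseteq K_m,\ |K|=2^{-i}}|c_K| .
\]
Summing over $m$, and using the Cauchy--Schwarz inequality and \eqref{eq:tents},
\begin{equation}\label{eq:fine}
\sum_md_m\le\sum_{i\ge j}2^{j/2}\,\frac{2^{-i/2}\beta_i}2\le\frac{\bar\beta_j}2\le3Nr .
\end{equation}

The coarser scales control the second differences. On the grid $\frac1N\Z$, the function $F$ agrees with $F_j$, which is an affine function plus the tents of levels $i<j$. The slope of a tent of level $i$ jumps only at grid points, and the absolute values of its jumps add up to at most $2^{i+3}|c_K|$. Thus, by \eqref{eq:tents},
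\begin{equation}\label{eq:coarse}
\sum_{m=1}^{N-1}\Big|F\big(\tfrac{m+1}N\big)-2F\big(\tfrac mN\big)+F\big(\tfrac{m-1}N\big)\Big|\le2^{-j}\sum_{i<j}2^{i+3}\,\frac{\beta_i}2\le4\bar\beta_j\le24Nr .
\end{equation}

Set $z_m:=\lfloor F(m/N)/r\rfloor$ and $h_m:=\lceil d_m/r\rceil$. Rounding changes each second difference by at most $2$ and each $d_m/r$ by at most $1$. So \eqref{eq:fine} and \eqref{eq:coarse} imply \eqref{eq:data}. Finally, on $K_m$ we have $|F-rz|\le d_m+r\le r(h_m+1)$, and so the corresponding bracket contains $F$.
\end{proof}

\section{Small ball probability and the variance}\label{sec:var}

In this section we prove Theorem~\ref{thm:var}. The point is that when $\tau(n,k)$ is slightly above $q$, linearly many edges are pivotal for $\{\tau(n,k)\le q\}$.

Since $G$ is not a point mass, we can fix $t_*\ge0$ and $\delta\in(0,1]$ with $G([0,t_*])>0$ and $G([t_*+\delta,\infty))>0$. Call an edge \emph{heavy} if its weight is at least $t_*+\delta$. The following proposition is proved in Section~\ref{sec:geo}.

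\begin{prop}\label{prop:heavy}
For $1\le k\le n$, with probability at least $1-C/n$, every geodesic for $\tau(n,k)$ has at least $cn$ heavy edges.
\end{prop}

\begin{lem}\label{lem:pivotal}
Let $\Gamma$ be a non-empty family of crossings contained in $Q$ and let $\tau_\Gamma:=\min_{\gamma\in\Gamma}T(\gamma)$. Let $H$ be the largest number of heavy edges on a minimizer. For every $q\in\R$,
\[
\E\big[H\,\one_{\{q<\tau_\Gamma\le q+\delta\}}\big]\le C\sum_eI_e(A(\Gamma,q)).
\]
\end{lem}

\begin{proof}
Let $A=A(\Gamma,q)$ and let $\theta_e$ be as in \eqref{eq:geom}. The number $s_*:=-\Phi^{-1}(G([0,t_*]))$ is finite, and $\xi_e\ge s_*$ implies $t_e\le t_*$.

Suppose that $q<\tau_\Gamma\le q+\delta$ and that $e$ is a heavy edge of a minimizer. Then $A$ fails, but it would occur if $t_e$ were lowered to any value at most $t_*$. Hence $\xi_e\le\theta_e\le s_*$. The ratio $\Phi/\varphi$ is bounded on $(-\infty,s_*]$, so
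\[
\P(\xi_e\le\theta_e\le s_*)=\E\big[\Phi(\theta_e)\one_{\{\theta_e\le s_*\}}\big]\le C\,\E[\varphi(\theta_e)]=C\,I_e(A).
\]
Summing over $e$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
The variable $\tau(n,k)$ is at most $t_*n$ with positive probability, and at least $(t_*+\delta)n$ with positive probability. Its variance is thus positive, and by adjusting the constants we may assume that $n$ is large.

Let $\Gamma$ be either $\cP_k(n)$ or the set of its tame members. By Propositions~\ref{prop:tame} and~\ref{prop:heavy}, outside an event of probability $C/n$ we have $\tau_\Gamma=\tau(n,k)$ and $H\ge cn$. Lemma~\ref{lem:pivotal} then gives
\[
\P\big(q<\tau(n,k)\le q+\delta\big)\le\frac Cn\sum_eI_e(A(\Gamma,q))+\frac Cn .
\]
We bound the sum by Proposition~\ref{prop:strips} for the first choice of $\Gamma$, and by Proposition~\ref{prop:columns} for the second. Covering $[x,x+1]$ by boundedly many intervals $(q,q+\delta]$ yields \eqref{eq:smallball}.

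Let $\rho$ be the right side of \eqref{eq:smallball}, so that $\rho\le1/4$ for large $n$. With $s:=1/(8\rho)$,
\[
\P\big(|\tau(n,k)-\E\tau(n,k)|\le s\big)\le(2s+1)\rho\le\tfrac12 .
\]
Therefore $\var(\tau(n,k))\ge s^2/2$, which is \eqref{eq:var}.
\end{proof}

\section{Noise sensitivity for being above a given level}\label{sec:ns}

Theorems~\ref{thm:main} and~\ref{thm:gauss} reduce to the following estimate.

\begin{prop}\label{prop:ns}
For all $n\ge2$, $1\le k\le n$ and $q\in\R$,
\[
\sum_eI_e\big(\{\tau(n,k)\le q\}\big)^2\le C(\log n)^{-1/9}.
\]
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gauss}]
By Propositions~\ref{prop:strips} and~\ref{prop:ns}, $\sum_eI_e(A)^2\le C\Delta(n,k)$ for each event $A=\{\tau(n,k)\le q'\}$. Letting $q'\uparrow q$, the same bound holds for the decreasing event $A=\{\tau(n,k)<q\}$. Replacing $\one_A$ by $f=1-\one_A$ changes neither $\Inf_e$ nor the covariances. Both theorems now follow from \eqref{eq:twopoint} and the Quantitative BKS Theorem.
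\end{proof}

The proof of Proposition~\ref{prop:ns} uses two lemmas. The first shows that fast crossings of nearly full height are rare.

\begin{lem}\label{lem:tall}
Let $\lambda/n\le\eta\le1/100$ and $(1-\eta)n<k\le n$, and suppose that $\P(\tau(n,k)>q)\ge\eta$. Then the probability that $Q$ contains a tame crossing of height greater than $(1-\eta)n$ and weight at most $q$ is at most $40\sqrt{\eta\log(1/\eta)}$.
\end{lem}

The second shows that, without such crossings, the vertical position of the square hardly matters.

\begin{lem}\label{lem:shift}
Let $\eta\in(0,1)$. Let $\Gamma$ be a family of crossings of height at most $(1-\eta)n$ which is invariant under vertical translations. For an integer $j\ge0$, let $A^j$ be the event that some $\gamma\in\Gamma$ contained in $Q+j\mathrm e_2$ has $T(\gamma)\le q$. Then
\[
\P(A^0\triangle A^j)\le\frac{2j}{\eta n}.
\]
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:ns}]
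We may assume that $n$ is large. Let $A:=\{\tau(n,k)\le q\}$ and set
\[
\eta:=(\log n)^{-1/4},\qquad J:=\big\lceil n(\log n)^{-3/8}\big\rceil .
\]
If $\P(A^c)<\eta$, the claim follows from \eqref{eq:bessel}. So assume that $\P(A^c)\ge\eta$.

Let $\Gamma$ be the family of all tame crossings of height at most $\min\{k,(1-\eta)n\}$, and define $A^j$ as in Lemma~\ref{lem:shift}. Then $A^0\subseteq A$. On $A\setminus A^0$, a geodesic for $\tau(n,k)$ has weight at most $q$, and it either is not tame or has height greater than $(1-\eta)n$. The latter is possible only if $k>(1-\eta)n$. By Proposition~\ref{prop:tame} and Lemma~\ref{lem:tall},
\begin{equation}\label{eq:AA0}
\P(A\triangle A^0)\le\frac Cn+40\sqrt{\eta\log(1/\eta)}\le C(\log n)^{-1/9}.
\end{equation}

For $e\in E(\Z^2)$ put
\[
w_e:=I_e(A^0),\qquad\bar w_e:=\frac1J\sum_{j=0}^{J-1}I_e(A^j)=\frac1J\sum_{j=0}^{J-1}w_{e-j\mathrm e_2},
\]
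where the equality holds by translation invariance. By \eqref{eq:bessel}, Lemma~\ref{lem:shift} and convexity,
\begin{equation}\label{eq:wwbar}
\|w-\bar w\|_2^2\le\max_{j<J}\P(A^0\triangle A^j)\le\frac{2J}{\eta n}\le C(\log n)^{-1/8}.
\end{equation}

Let $W(x):=\sum_{e:\,x(e)=x}w_e$. Since $w\ge0$, we have $0\le\bar w_e\le W(x(e))/J$. Also $\sum_{e:\,x(e)=x}\bar w_e=W(x)$. Proposition~\ref{prop:columns}, applied to the members of $\Gamma$ contained in $Q$, therefore gives
\begin{equation}\label{eq:wbar}
\|\bar w\|_2^2\le\frac1J\sum_xW(x)^2\le\frac{Cn}{J\sqrt{\log n}}\le C(\log n)^{-1/8}.
\end{equation}
By \eqref{eq:bessel} and the triangle inequality,
\[
\Big(\sum_eI_e(A)^2\Big)^{1/2}\le\P(A\triangle A^0)^{1/2}+\|w-\bar w\|_2+\|\bar w\|_2 .
\]
Inserting \eqref{eq:AA0}, \eqref{eq:wwbar} and \eqref{eq:wbar} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tall}]
Consider the two diagonal bands
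\[
D^+:=\{u\in Q:|u_2-u_1|\le4\eta n\},\qquad D^-:=\{u\in Q:|u_2-(n-u_1)|\le4\eta n\}.
\]

\emph{Step 1: a tall tame crossing lies in a band.} Let $\gamma\subseteq Q$ be tame, and suppose that it visits $u$ before $v$ with $|u_2-v_2|>(1-\eta)n$. By the reflection $y\mapsto n-y$ we may assume that $u_2<\eta n$ and $v_2>(1-\eta)n$. Since $\lambda\le\eta n$, \eqref{eq:tame} gives $v_1-u_1>(1-2\eta)n$. Hence $u_1<2\eta n$ and $v_1>(1-2\eta)n$. For any $z\in\gamma$, \eqref{eq:tame2} yields
\[
z_2\le u_2+|z_1-u_1|+\lambda\le z_1+4\eta n,\qquad z_2\ge v_2-|v_1-z_1|-\lambda\ge z_1-4\eta n .
\]
Thus $\gamma\subseteq D^+$.

Let $\mathcal D^\pm$ be the event that $D^\pm$ contains a tame crossing of weight at most $q$, and put $d:=\P(\mathcal D^+)=\P(\mathcal D^-)$. By Step 1, the probability in the lemma is at most $2d$.

\emph{Step 2: recombining the two diagonals.} Both events are decreasing, so Harris' inequality gives $\P(\mathcal D^+\cap\mathcal D^-)\ge d^2$. On this intersection choose tame crossings $\gamma^\pm\subseteq D^\pm$ of weight at most $q$. The path $\gamma^+$ starts below $\gamma^-$ and ends above it, so by planarity they share a vertex $z$. As $z\in D^+\cap D^-$, both coordinates of $z$ are within $4\eta n$ of $n/2$.

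Let $u$ be a vertex of either path which comes before $z$. If $u_1>z_1$, then $|u_2-z_2|\le\lambda$ by \eqref{eq:tame}. Then $|u_2-n/2|\le5\eta n$, and so $|u_1-n/2|\le9\eta n$ because $u$ is in one of the bands. In all cases $u_1\le n/2+9\eta n$. In the same way, a vertex $u$ which comes after $z$ has $u_1\ge n/2-9\eta n$.

It follows that the walk which runs along $\gamma^+$ up to $z$, and along $\gamma^-$ afterwards, stays in
\[
R:=\big\{u\in Q:\ |u_2-\min\{u_1,n-u_1\}|\le22\eta n\big\}.
\]
The walk formed by the other two pieces stays in the image of $R$ under $y\mapsto n-y$. The weights of the two walks add up to at most $2q$, so one of them has weight at most $q$. Erasing loops and using the reflection symmetry, we get
\begin{equation}\label{eq:V}
\P(R\text{ contains a crossing of weight at most }q)\ge d^2/2 .
\end{equation}

\emph{Step 3: independent trials.} Let $s:=\lceil45\eta n\rceil\le46\eta n$. The translates $R+is\,\mathrm e_2$, $i\ge0$, are disjoint. Since $R\subseteq[0,n]\times[0,0.72n]$, those with $is\le0.28n$ lie in $Q$, and there are at least $1/(200\eta)$ of them. A crossing inside one of them has height at most $0.72n\le k$. By independence and \eqref{eq:V},
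\[
\eta\le\P(\tau(n,k)>q)\le\exp\Big(-\frac{d^2}{400\eta}\Big).
\]
Hence $d\le20\sqrt{\eta\log(1/\eta)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
For $i\in\Z$, let $Y_i$ be the event that some $\gamma\in\Gamma$ whose lowest row is $i$ has $T(\gamma)\le q$. Put $M:=\lfloor\eta n\rfloor$ and
\[
Z_i:=Y_i\setminus(Y_{i+1}\cup\dots\cup Y_{i+M}).
\]
The $Z_i$ all have the same probability, and $Z_0,\dots,Z_M$ are disjoint. So $\P(Z_i)\le1/(M+1)\le1/(\eta n)$.

Suppose that $A^0\setminus A^j$ occurs. A member of $\Gamma$ with lowest row in $[j,j+M]$ is contained in $Q+j\mathrm e_2$, so none of $Y_j,\dots,Y_{j+M}$ occurs. A crossing which realizes $A^0$ is not contained in $Q+j\mathrm e_2$, so $Y_i$ occurs for some $0\le i<j$. For the largest such $i$, the event $Z_i$ occurs. Thus $\P(A^0\setminus A^j)\le j/(\eta n)$. Since $\P(A^0)=\P(A^j)$, the event $A^j\setminus A^0$ has the same probability.
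\end{proof}

\section{The geometry of geodesics}\label{sec:geo}

It remains to prove Propositions~\ref{prop:tame} and~\ref{prop:heavy}. In both we may assume that $n$ is large. We use the concentration inequality of Talagrand \cite[Proposition 8.3]{Tal} and the estimate of Alexander \cite[Theorem 3.2]{Alex}; see also \cite[Chapter 3]{ADH}. Below, $\|\cdot\|$ is the $\ell^1$ norm.

\begin{thm}[Talagrand; Alexander]\label{thm:conc}
Under \eqref{REG}, for $x\in\Z^2$ with $\|x\|\ge2$ and for $0\le s\le c\|x\|$,
\begin{gather*}
\P\big(|T(0,x)-\E T(0,x)|\ge s\big)\le C\exp(-cs^2/\|x\|),\\
\mu(x)\le\E T(0,x)\le\mu(x)+C\|x\|^{1/2}\log\|x\| .
\end{gather*}
\end{thm}

\begin{lem}\label{lem:omega}
Let $\Omega$ be the event that $|T(u,v)-\mu(v-u)|\le n^{2/3}$ for all vertices $u,v\in[-n,2n]^2$. Then $\P(\Omega^c)\le C/n$.
\end{lem}

\begin{proof}
If $\|v-u\|\ge\sqrt n$, apply Theorem~\ref{thm:conc} with $s=\|v-u\|^{3/5}$. The required inequality then fails with probability at most $C\exp(-cn^{1/10})$. If $\|v-u\|<\sqrt n$, then $\mu(v-u)\le C\sqrt n$ and $T(u,v)$ is at most a sum of $\sqrt n$ independent weights. By the exponential moment, the inequality fails with probability at most $\exp(-cn^{2/3})$. A union bound over the $O(n^4)$ pairs finishes the proof.
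\end{proof}

\subsection{Proof of Proposition~\ref{prop:tame}}

If $k\le\lambda$, every member of $\cP_k(n)$ is tame. So let $k>\lambda$ and work on the event $\Omega$. We first show that
\begin{equation}\label{eq:upper}
\tau(n,k)\le\mu_0n+3n^{5/6}.
\end{equation}
Choose vertices $v^0,\dots,v^r$, in order along the row $\lfloor n/2\rfloor$, from the left side of $Q$ to the right side, with gaps at most $n^{5/6}$ and $r\le2n^{1/6}$. Join $v^{i-1}$ to $v^i$ by a path of weight at most $\mu_0\|v^i-v^{i-1}\|+n^{2/3}+1$. This path cannot reach $\ell^\infty$ distance $\lceil2n^{5/6}\rceil$ from $v^{i-1}$. Indeed, by \eqref{eq:norm} its weight would then be at least $2\mu_0n^{5/6}-n^{2/3}$, which is too much. The concatenation of the $r$ paths therefore contains a crossing in $Q$ of height at most $6n^{5/6}\le k$. Its weight is at most $\mu_0n+r(n^{2/3}+1)$, and \eqref{eq:upper} follows.

Now let $\gamma$ be a geodesic for $\tau(n,k)$ which visits $u$ before $v$. Cut $\gamma$ at these two vertices, and apply the definition of $\Omega$ and \eqref{eq:norm} to the three pieces. This gives
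\[
T(\gamma)\ge\mu_0\big(u_1+|u_2-v_2|+n-v_1\big)-3n^{2/3}.
\]
Comparing with \eqref{eq:upper}, we get $|u_2-v_2|\le v_1-u_1+Cn^{5/6}$. Since $Cn^{5/6}\le\lambda$ for large $n$, the geodesic is tame. \qed

\subsection{Proof of Proposition~\ref{prop:heavy}}

We adapt the argument of \cite[Section 2.3]{DE}. It relies on Marchand's planar extension \cite{Mar} of the strict comparison theorem of van den Berg and Kesten \cite{BK}; see also \cite[Theorem 2.12]{ADH}. We need the following case: if two different laws satisfy \eqref{REG} and one stochastically dominates the other, then the larger law has a strictly larger time constant in direction $\mathrm e_1$.

Let $t_e^+:=t_e+\one_{\{e\text{ is heavy}\}}$, and denote by $T^+$ and $\mu_0^+$ the corresponding path weights and time constant. The law of $t_e^+$ satisfies \eqref{REG}, so $\kappa:=(\mu_0^+-\mu_0)/5>0$. Apply Lemma~\ref{lem:omega} and \eqref{eq:norm} to the new weights. With probability at least $1-C/n$, every crossing $\gamma$ contained in $Q$ satisfies
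\begin{equation}\label{eq:plus}
T^+(\gamma)\ge\mu_0^+n-n^{2/3}\ge(\mu_0+4\kappa)n .
\end{equation}

Fix $\ell$ with $\E T(0,\ell\mathrm e_1)<(\mu_0+\kappa)\ell$. For $\ell'\ge\ell$, let $X$ be the least weight of a path from $0$ to $\ell\mathrm e_1$ inside $[-\ell',\ell']^2$. It is bounded by the weight of the straight segment. By dominated convergence we can fix an integer $\ell'$ such that $\E X<(\mu_0+\kappa)\ell$.

Suppose first that $k\ge2\ell'$. For $0\le i<\lceil n/\ell\rceil$, let $X_i$ be the translate of $X$ by $(i\ell,\lfloor n/2\rfloor)$. Concatenating the optimal paths produces a walk which contains a member of $\cP_k(n)$. So $\tau(n,k)\le\sum_iX_i$. The $X_i$ have finite variance and a bounded range of dependence. By Chebyshev's inequality, $\tau(n,k)\le(\mu_0+2\kappa)n$ with probability at least $1-C/n$. When this and \eqref{eq:plus} both hold, each geodesic $\gamma$ has $T^+(\gamma)-T(\gamma)\ge2\kappa n$ heavy edges.

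Suppose now that $k<2\ell'$. Each member of $\cP_k(n)$ is then contained in $2\ell'$ consecutive rows of $Q$. Fix such a set of rows. The number of $x\in\{0,\dots,n-1\}$ for which all $2\ell'$ horizontal edges between columns $x$ and $x+1$ are heavy is binomial, with $n$ trials and a fixed positive success probability. It is therefore at least $cn$ with probability at least $1-e^{-cn}$. A crossing in these rows uses a heavy edge for each such $x$. A union bound over the at most $n$ sets of rows completes the proof. \qed

\end{document}
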